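# Hölder continuity of the gradient for the (1,p)-Laplace equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of $u_t-\Delta_1u-\Delta_pu=f$, and of its stationary version, have Hölder continuous spatial gradient across the facet $\{\nabla u=0\}$. The result holds in every dimension and for every $p>1$, under the integrability condition on $f$ that is sharp for the heat equation. Previously the gradient was known only to be continuous. The proof compares level sets with area-minimizing hypersurfaces. An explicit solution shows that for $p=2$ the Hölder exponent cannot exceed $2/3$, even when $f=0$.

## 1. Introduction

Let $n\ge2$ and $1<p<\infty$. We study
$$u_t-\Delta_1u-\Delta_pu=f,\qquad \Delta_qu=\operatorname{div}(|\nabla u|^{q-2}\nabla u).\tag{1.1}$$
For $p=2$ this equation describes laminar Bingham flow [DL]. It is the model for the nonlocal evolutions studied by Górny, Mazón and Toledo [GMT].

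A *weak solution* is a function $u\in L^p_{\rm loc}(W^{1,p}_{\rm loc})$ for which there is a vector field $z$ with $|z|\le1$ and $z\cdot\nabla u=|\nabla u|$ a.e., such that, in distributions,
$$u_t=\operatorname{div}\sigma+f,\qquad \sigma=z+|\nabla u|^{p-2}\nabla u.$$

The ellipticity ratio of (1.1) is of order $1+|\nabla u|^{1-p}$. It blows up at the facet, so the $C^{1,\alpha}$ theory of the $p$-Laplacian does not apply.

**Previous results.** Continuity of the gradient was treated by Fuchs and Seregin [FS] for $n=p=2$, and by Giga and Tsubouchi [GT] for convex stationary solutions. The strongest general results are due to Tsubouchi.

* Stationary solutions are $C^1$ if $f\in L^q$ with $q>n$ [T2].
* Energy solutions of (1.1) have continuous spatial gradient if $f\in L^s_tL^q_x$ with $n/q+2/s<1$. When $p\le 2n/(n+2)$, one also assumes $u\in L^\varsigma_{\rm loc}$ for some $\varsigma>n(2-p)/p$ [T3].

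These proofs truncate the gradient at a height $\delta>0$, and their Hölder exponents depend on $\delta$. As stated in [T3, §1.2], "the Hölder continuity of a spatial gradient is an open problem even for stationary problems". We solve this problem for the scalar equation (1.1).

**Theorem 1.** There are $\alpha_0\in(0,1)$ and $C$, depending only on $n$ and $p$, with the following property. If $\Delta_1u+\Delta_pu=0$ weakly in $B_2$ and $|\nabla u|\le L$, where $L\ge1$, then
$$|\nabla u(x)-\nabla u(y)|\le CL|x-y|^{\alpha_0}\qquad(x,y\in B_1).$$

Write $Q_r(x,t)=B_r(x)\times(t-r^2,t)$ and $Q_r=Q_r(0,0)$.

**Theorem 2.** Let $u$ be a weak solution of (1.1) in $Q_2$ with $|\nabla u|\le L$. Suppose that for some $\beta>0$,
$$\iint_{Q_r(x,t)}|f|\le Kr^{n+1+\beta}\qquad\text{whenever }Q_r(x,t)\subset Q_2.\tag{1.2}$$
Then in $Q_1$
$$|\nabla u(x,t)-\nabla u(y,s)|\le C\big(|x-y|+|t-s|^{1/2}\big)^{\alpha},$$
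where $\alpha=\alpha(n,p,\beta)>0$ and $C=C(n,p,\beta,K,L)$.

Tsubouchi's theorems give local boundedness of $\nabla u$, and Hölder's inequality gives (1.2). So Theorem 2 has the following consequence.

**Corollary 3.**

1. Every weak solution of $-\Delta_1u-\Delta_pu=f\in L^q_{\rm loc}$, $q>n$, belongs to $C^{1,\alpha}_{\rm loc}$, with $\alpha=\alpha(n,p,q)>0$.
2. Under the hypotheses of [T3] recalled above, solutions of (1.1) satisfy $\nabla u\in C^{\alpha,\alpha/2}_{\rm loc}$, with $\alpha=\alpha(n,p,q,s)>0$.

The function $(|x|-1)_+^{p'}/p'$ solves $\Delta_1u+\Delta_pu=n$, and it was suggested in [T3] that it may indicate the best possible regularity. For $p=2$ that would be $C^{1,1}$. Solutions can in fact be less regular.

**Theorem 4.** There is an entire solution of $\Delta_1u+\Delta u=0$ that is not in $C^{1,\alpha}_{\rm loc}$ for any $\alpha>2/3$.

Our exponent $\alpha_0$ comes from a compactness argument and is not explicit. We do not treat systems or boundary regularity.

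**The method.** Where $|\nabla u|\approx M\ll1$, diffusion across level sets is weaker than diffusion along them by the factor $\varepsilon^2\approx M^{p-1}$. We therefore replace balls by layers of relative thickness $\varepsilon$ around a level set. The key step, Proposition 3.1, shows that if $|\nabla u|$ is almost maximal at one point of a layer, then $u$ is regular in a smaller layer, with thresholds independent of $\varepsilon$. Compactness alone makes the level sets flat only up to an error $o(1)$, which may be much larger than the layer. We show instead that they lie within $o(\varepsilon)$ of minimal graphs.

The use of solution-dependent neighbourhoods follows DiBenedetto's intrinsic scaling [D]. Combining a weak Harnack inequality with small-perturbation regularity follows [CF, JS]. Replacing level sets by solutions of Plateau's problem comes from the least gradient problem [SWZ].

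## 2. Tools

We write $x=(x',x_n)$, and $B'_r$ denotes a ball in $\mathbb R^{n-1}$. The average over a set $A$ is $\langle\cdot\rangle_A$. Integrals over hypersurfaces are taken with respect to $\mathcal H^{n-1}$. For a set $G$ of locally finite perimeter, $\partial^*G$ is the reduced boundary, $\partial G$ is its closure, and $N$ is the inner normal.

**(A) Known regularity.** Solutions of $b\Delta_1u+\Delta_pu=0$, $b>0$, are $C^1$ [T2]. By standard elliptic theory they are then smooth on $\{\nabla u\ne0\}$. For $b=1$ they satisfy [T1]
$$\sup_{B_{r/2}}|\nabla u|\le C\big(1+\langle|\nabla u|^p\rangle_{B_r}^{1/p}\big).$$

**(B) Weak Harnack inequality.** Let $Z_j\ge0$ be continuous viscosity solutions of $\mathcal M^-(D^2Z_j)\le CZ_j$ in $B_R$, where $\mathcal M^-$ is a fixed Pucci operator. If $Z_j(0)\to0$, then $Z_j\to0$ in measure in $B_{c(n)R}$.

For $C=0$ this follows from [CC, Theorem 4.8]. The general case reduces to it by adding a variable and considering $Z_j(x)\cos(x_{n+1}/R)$.

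**(C) Minimal boundaries.** See [G, M] for the first and third statements.

1. Suppose that in each ball the sets $E_j$ have bounded perimeter and minimize perimeter up to an additive error tending to zero. Then a subsequence converges in $L^1_{\rm loc}$ to a perimeter minimizer, and the perimeter measures converge weakly.
2. If $E$ is a nontrivial perimeter minimizer in $\mathbb R^n$, then $\mathbb R^n\setminus\partial E$ has exactly two components [BG, Theorem 1]. In particular, if $\partial E$ contains a hyperplane, then $E$ is a half-space.
3. (De Giorgi) If minimizers converge in $L^1$ in a ball to a half-space, then on compact subsets their boundaries are eventually minimal graphs converging smoothly to the hyperplane.
4. If $G$ minimizes perimeter in a ball $B$ and $\Sigma=\partial^*G\cap B$, the Sobolev inequality [MS; Si, §18] gives
$$\int_\Sigma\varphi\le C(n)\,\mathcal H^{n-1}(\Sigma\cap\{\varphi>0\})^{1/(n-1)}\int_\Sigma|\nabla_\Sigma\varphi|$$
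for Lipschitz $\varphi\ge0$ vanishing on $\Sigma$ near $\partial B$.

**(D) Savin's theorem** [Sa]. Let $\mathcal F(M,\xi,X)$ be nondecreasing in the symmetric matrix $M$, with $\mathcal F(0,0,X)=0$ for $X\in B_1$. Suppose that $\mathcal F$ is uniformly elliptic and bounded in $C^2$ on $\{|M|,|\xi|\le\delta\}$. Then every viscosity solution of $\mathcal F(D^2v,\nabla v,X)=0$ in $B_1$ with $|v|\le c$ satisfies $\|v\|_{C^2(B_{1/2})}\le\delta$. Here $c>0$ depends only on $n$, $\delta$ and these bounds.

We use (D) in the following form.

**Lemma 2.1.** Let $A_j(X,\xi)\to A(X,\xi)$ and $f_j(X,\xi)\to0$ in $C^\infty(\overline B_1\times\overline B_{1/2}(e_n))$, where the matrices are symmetric and $A$ is positive definite. Let $w_j\in C^1(B_1)$ be smooth on $\{|\nabla w_j-e_n|<1/2\}$ and satisfy there
$$A_j(X,\nabla w_j):D^2w_j=f_j(X,\nabla w_j).$$
If $w_j\to X_n$ uniformly, then $\|w_j-X_n\|_{C^2(B_{1/2})}\le1$ for large $j$.

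*Proof.* The linearization of the limit equation at $X_n$ is $A(X,e_n):D^2$. With Dirichlet conditions it is invertible in Schauder spaces. The implicit function theorem therefore gives solutions $\bar w_j$ of the $j$-th equation with $\bar w_j\to X_n$ in $C^5(\overline B_1)$.

Let $\chi\ge0$ be smooth, equal to $1$ on $B_{1/8}$, and supported in $B_{1/4}$. Then $v=w_j-\bar w_j$ is a viscosity solution of
$$\chi(\nabla v)\big[A_j(X,\nabla\bar w_j+\nabla v):(D^2\bar w_j+D^2v)-f_j(X,\nabla\bar w_j+\nabla v)\big]=0.$$
Indeed, at a contact point either $\chi(\nabla v)=0$ or $v$ is a classical solution nearby. Now apply (D) with $\delta=1/8$. ∎

## 3. Regularity in a layer

For $0<\varepsilon<1$, call $u$ an *$\varepsilon$-solution* if
$$\operatorname{div}\sigma=0,\qquad\sigma=(1-\varepsilon^2)z+\varepsilon^2|\nabla u|^{p-2}\nabla u,$$
with $z$ as in the definition of weak solution.

**Proposition 3.1.** There are $\alpha\in(0,1/2]$ and $C$, depending only on $n$ and $p$, with the following property. Let $u$ be an $\varepsilon$-solution in $B_{1/\alpha}$ with $u(0)=0$, $|\nabla u(0)|=1$ and
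$$|\nabla u(x)|\le\big(1+|x|+|u(x)|/\varepsilon\big)^\alpha.\tag{3.1}$$
Then $u$ is $C^2$ near the set $\{|x|\le2,\ |u|\le2\varepsilon\}$, and $|D^2u|\le C/\varepsilon$ on that set.

The proof occupies the rest of this section. Suppose the proposition is false, and take counterexamples $(u_j,\varepsilon_j)$ with $\alpha=1/j$ and $C=j$. Rotate so that $\nabla u_j(0)=e_n$. We drop the index $j$ and pass to subsequences freely. Limits and $o(1)$ refer to $j\to\infty$. Put
$$U=u/\varepsilon,\qquad\rho=|\nabla u|,\qquad\nu=\nabla u/\rho,\qquad\Pi=I-\nu\otimes\nu,\qquad g=1-\varepsilon^2+\varepsilon^2\rho^{p-1}.$$
Thus $|\sigma|\le g$ a.e., and $\sigma=g\nu$ on $\{\rho>0\}$.

For each fixed $R$, (3.1) gives
$$\rho\le1+o(1)\quad\text{on }\{|x|\le R,\ |U|\le R\}.\tag{3.2}$$
Also, $S=\sup_{B_R}\rho\ge1$ satisfies $S\le((1+2R)S/\varepsilon)^\alpha$. Hence
$$\sup_{B_R}\rho\le\big((1+2R)/\varepsilon\big)^{2\alpha}.\tag{3.3}$$

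### Step 0. A supersolution, and reduction to $\varepsilon\to0$

On $\{\rho>0\}$ the equation reads $\mathcal Lu=0$, where
$$\mathcal L=b:D^2,\qquad b=\Pi+\lambda(\rho)\,\nu\otimes\nu,\qquad\lambda(\rho)=(p-1)\varepsilon^2\rho^{p-1}/g.$$
On the open set $\mathcal N=\{|\nabla u-e_n|<1/2\}$ we have $c\varepsilon^2\le\lambda\le C\varepsilon^2$ and $|\lambda'|\le C\lambda$. Differentiating the equation gives
$$\mathcal Lu_k+d\cdot\nabla u_k=0,\qquad d=\lambda'(\nu\cdot\nabla\rho)\,\nu-2(1-\lambda)\rho^{-1}\Pi\nabla\rho.$$
Write $|\zeta|_b^2=b\zeta\cdot\zeta$ and $\Gamma=\sum_k|\nabla u_k|_b^2$. Since $\nabla\rho=\sum_k\nu_k\nabla u_k$, on $\mathcal N$ we have
$$|d\cdot\zeta|\le C|\nabla\rho|_b|\zeta|_b\le C\Gamma^{1/2}|\zeta|_b.$$
So $\omega=|\nabla u+e_n|^2$ satisfies $\mathcal L\omega=2\Gamma-d\cdot\nabla\omega\ge-C|\nabla\omega|_b^2$. For a large $K_0=K_0(n,p)$ it follows that
$$\phi:=1-e^{K_0(\omega-4)}\quad\text{satisfies}\quad\mathcal L\phi\le0\ \text{ in }\mathcal N,\qquad\phi(0)=0.$$
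Moreover $\omega=2\rho^2+2-|\nabla u-e_n|^2$. Hence there is $c_0=c_0(n,p)\in(0,1)$ such that, on any set where $\rho\le1+o(1)$,
$$\phi\ge c_0|\nabla u-e_n|^2-o(1).\tag{3.4}$$

Suppose first that $\varepsilon$ has a positive limit. Then $\mathcal L$ is uniformly elliptic in $\mathcal N$, and (3.3) gives $\rho\le1+o(1)$ on every ball. Apply (B) to $\min(\phi+\eta,c_0/4)$, where $\eta\to0$ absorbs the error in (3.4). We find that $\nabla u\to e_n$ locally in measure, so $u\to x_n$ locally uniformly. Lemma 2.1 then bounds $D^2u$ on $\overline B_2$, a contradiction.

From now on, $\varepsilon\to0$.

### Step 1. A Harnack inequality in the variables $(x',U)$

We do not know that $Y(x)=(x',U(x))$ is injective, so we minimize over its fibres. Fix $R$ and let
$$\mathcal D=\{|x'|\le R,\ |x_n|\le1,\ |U|\le R\}.$$
By (3.2) and (3.4), we can choose $\eta\to0$ such that
$$\Phi:=\phi+x_n^2+\eta\ \ge\ c_0\big(|\nabla u-e_n|^2+x_n^2+\varepsilon^2\big)\quad\text{on }\mathcal D.$$
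On $\mathcal D\cap\mathcal N$ we then have
$$\mathcal L\Phi\le2b_{nn}=2(1-\nu_n^2+\lambda\nu_n^2)\le C\Phi.$$
For $|x'|,|s|<R$ define, with $\inf\emptyset=\infty$,
$$Z(x',s)=\min\Big(\frac{c_0}4,\ \inf\{\Phi(x):x\in\mathcal D,\ Y(x)=(x',s)\}\Big).$$

By compactness, $Z$ is lower semicontinuous. Where $Z<c_0/4$, the infimum is attained at a point $x_0\in\mathcal N$ interior to $\mathcal D$. There $u_n>1/2$, so $Y$ is a local diffeomorphism. Hence $Z$ is continuous.

Let a smooth function $\psi$ touch $Z$ from below. If $Z=c_0/4$ at the contact point, then $D^2\psi\le0$ there. Otherwise $\psi\circ Y$ touches $\Phi$ from below at a point $x_0$ as above. Since $\mathcal LY=0$, at the contact point we get
$$A:D^2\psi\le CZ,\qquad A=DY\,b\,DY^T(x_0).$$
Here
$$A\zeta\cdot\zeta=|\Pi(\zeta',0)|^2+\varepsilon^{-2}\lambda\,(\varepsilon\nu'\cdot\zeta'+\rho\zeta_n)^2.$$
Since $|\Pi(\zeta',0)|\ge\nu_n|\zeta'|\ge|\zeta'|/3$, this form is comparable to $|\zeta|^2$, uniformly in $\varepsilon$.

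Thus (B) applies to $Z$, because $Z(0)\le\eta\to0$. As $R$ is arbitrary, along a subsequence
$$\inf\{|\nabla u(x)-e_n|+|x_n|:\ |x_n|\le1,\ U(x',x_n)=s\}\longrightarrow0\tag{3.5}$$
for a.e. $(x',s)\in\mathbb R^n$.

### Step 2. Almost every level set becomes flat

Call $s$ *regular* if, for every $j$, the set $\{U=s\}$ has locally finite $\mathcal H^{n-1}$ measure and meets $\{\rho=0\}$ in an $\mathcal H^{n-1}$-null set. Call $s$ *good* if, in addition, (3.5) holds for a.e. $x'$. By the coarea formula and Fubini's theorem, a.e. $s$ is good.

Put $F_s=\{U>s\}$. For regular $s$, the reduced boundary $\partial^*F_s$ agrees with $\{U=s\}$ up to a null set, and its inner normal is $\nu$.

We adopt the convention that $\nu\cdot N=1$ where $\rho=0$. If $s$ is regular and $G\triangle F_s\Subset B_R$, we have the *flux inequality*
$$\int_{\{U=s\}\cap B_R}g\ \le\ \int_{\partial^*G\cap B_R}g\,\nu\cdot N.\tag{3.6}$$
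To see this, mollify $\sigma$. The mollified fields are divergence free, so they have equal fluxes through the two boundaries. They converge to $g\nu$ on the open set $\{\rho>0\}$. Their norms are at most the mollifications of the continuous function $g$. Fatou's lemma gives (3.6).

By (3.3), $g\to1$ uniformly on $B_R$. So (3.6) yields
$$\operatorname{Per}(F_s;B_R)\le(1+o(1))\operatorname{Per}(G;B_R).$$
Taking $G=F_s\setminus B_{R'}$ and letting $R'\uparrow R$ bounds the perimeters. Thus (C1) applies.

Let $s$ be good, and put $T_\delta=\{U=s,\ |\nabla u-e_n|+|x_n|<\delta\}$. Projection does not increase area. So (3.5) gives, for every ball $D\subset\mathbb R^{n-1}$ and every $\delta>0$,
$$\liminf\mathcal H^{n-1}\big(T_\delta\cap(D\times\mathbb R)\big)\ge|D|.\tag{3.7}$$
Hence the boundary of any subsequential limit of $F_s$ contains $\{x_n=0\}$. By (C2), the limit is a half-space. It follows that
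$$\mathcal H^{n-1}(\{U=s\}\cap B_R)\to|B'_R|.$$
Comparing with (3.7), the part of $\{U=s\}\cap B_R$ outside $T_\delta$ has measure at most $C_R\delta+o(1)$. Using (3.2) and letting $\delta\to0$, we obtain for every good $s$ and every $R$
$$\int_{\{U=s\}\cap B_R}|\nabla u-e_n|\to0,\qquad F_s\to\{x_n>0\}\ \text{ in }L^1_{\rm loc}.\tag{3.8}$$
The first limit determines the orientation in the second.

### Step 3. Comparison with Plateau's problem

Let $B=B_{10}$ and $O=B_{11}$. For good $s$, let $G=G_s$ minimize $\operatorname{Per}(\cdot\,;O)$ among sets equal to $F_s$ outside $B$. We claim that
$$\sup_{\partial G\cap O}|U-s|\to0,\qquad U\le s+o(1)\ \text{ a.e. in }B\setminus G,\qquad U\ge s-o(1)\ \text{ a.e. in }B\cap G.\tag{3.9}$$

First we show that $\partial G\setminus B\subset\{U=s\}$. This is clear outside $\overline B$. Suppose $x\in\partial B$ and $U(x)<s$. Near $x$ we have $G\subset B$. Cutting a small spherical cap around $x$ off $G$ with a hyperplane strictly lowers the perimeter, unless $G$ has zero measure in that cap. So $x\notin\partial G$. If $U(x)>s$, argue with the complement.

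For $t>s$ put
$$\Sigma_t=\partial^*G\cap\{U>t\}\Subset B,\qquad a(t)=\mathcal H^{n-1}(\Sigma_t)\le C,\qquad S_t=\{U=t\}\cap G^{(0)},$$
where $G^{(0)}$ is the set of points at which $G$ has density zero. We consider regular $t$ such that $\mathcal H^{n-1}(\partial^*G\cap\{U=t\})=0$ for every $j$. Almost every $t$ has these properties.

Compare $G$ with $G\cup F_t$, and apply (3.6) at level $t$ with the competitor $G\cap F_t$. This gives
$$a(t)\le\mathcal H^{n-1}(S_t),\qquad\int_{S_t}g\le\int_{\Sigma_t}g\,\nu\cdot N.\tag{3.10}$$
Consequently
$$\int_{\Sigma_t}g\,(1-\nu\cdot N)\le\int_{\Sigma_t}g-\int_{S_t}g\le\varepsilon^2\Big(\int_{\Sigma_t}\rho^{p-1}-\int_{S_t}\rho^{p-1}\Big).$$

Let $m=\max(s,\sup_{\partial G\cap O}U)$ and $\Lambda=(12+|s|+|m|)^\alpha$. By (3.1), $\rho\le\Lambda$ on $\Sigma_t$. Also $g\ge1/2$ and $|\nabla_\Sigma U|^2\le2\varepsilon^{-2}\rho^2(1-\nu\cdot N)$. The powers of $\varepsilon$ cancel, and we get
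$$\int_{\Sigma_t}|\nabla_\Sigma U|^2\le4\Lambda^2\Big(\int_{\Sigma_t}\rho^{p-1}-\int_{S_t}\rho^{p-1}\Big)\le4\Lambda^{p+1}a(t).\tag{3.11}$$

We now use Stampacchia's truncation argument. The function $I(t)=\int_{\Sigma_t}(U-t)$ satisfies $I'=-a$ a.e. By (C4) and (3.11),
$$I(t)\le Ca(t)^{\frac1{n-1}+\frac12}\Big(\int_{\Sigma_t}|\nabla_\Sigma U|^2\Big)^{1/2}\le C_\Lambda\,a(t)^{\frac n{n-1}},\qquad C_\Lambda=C\Lambda^{\frac{p+1}2}.\tag{3.12}$$
Thus $(I^{1/n})'\le-\frac1nC_\Lambda^{-(n-1)/n}$ a.e. on $(s,m)$. Integrating,
$$m-t\le nC_\Lambda^{(n-1)/n}I(t)^{1/n}.\tag{3.13}$$
Since $I\le CC_\Lambda$, this gives
$$m-s\le C(12+|s|+|m|)^{\alpha(p+1)/2}.$$
As $\alpha\to0$, the numbers $m$ are bounded and $\Lambda\to1$.

Now fix a good $t>s$ of the kind considered above. By (3.8) and (3.10),
$$\int_{\Sigma_t}\rho^{p-1}-\int_{S_t}\rho^{p-1}\le a(t)-\mathcal H^{n-1}(S_t)+o(1)\le o(1).$$
Then (3.11)–(3.13) give $I(t)\to0$ and $m\le t+o(1)$. Letting $t\downarrow s$ shows that $m\to s$.

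For regular $t>m$ we have $\Sigma_t=\emptyset$, so (3.10) gives $\mathcal H^{n-1}(S_t)=0$. The bounded set $F_t\setminus G$ then has zero perimeter, and so it is null. This proves the upper bounds in (3.9). The lower bounds follow from the same argument applied to $-u$ and the complement of $G$.

By (3.9), within $B$ the set $G_s$ is eventually trapped between two good superlevel sets. By (3.8) it converges to $\{x_n>0\}$. By (C3), in the cylinder $B'_6\times(-6,6)\Subset B$ we have $G_s=\{x_n>h_s(x')\}$, where $h_s$ solves the minimal surface equation and $h_s\to0$ in $C^\infty$. In this cylinder (3.9) becomes
$$U\le s+o(1)\ \text{ on }\{x_n\le h_s\},\qquad U\ge s-o(1)\ \text{ on }\{x_n\ge h_s\}.\tag{3.14}$$

### Step 4. The minimal graphs are evenly spaced

The information so far concerns almost every level, so it does not exclude thick facets between levels. We exclude them by proving that, for good $s<t$,
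$$\frac{h_t-h_s}{\varepsilon}\to t-s\quad\text{uniformly in }B'_5.\tag{3.15}$$

Put $\tau=t-s$. By (3.14) and (3.2),
$$(h_t-h_s)/\varepsilon\ge\tau-o(1)\quad\text{in }B'_6.\tag{3.16}$$

For the opposite bound, fix $\varphi\in C_c^\infty(B'_2)$ with $0\le\varphi\le1$ and $\varphi=1$ on $B'_1$. For $y\in[0,1]$, let $G^y$ be obtained from $G_s$ by replacing the graph of $h_s$ with that of $h_s+\varepsilon y\varphi$. The first variation of area vanishes at $h_s$, so
$$\operatorname{Per}(G^y;O)\le\operatorname{Per}(G_s;O)+C\varepsilon^2y^2\le\operatorname{Per}(F_s;O)+C\varepsilon^2y^2.$$
By (3.8), $\int_{\{U=s\}\cap O}g=\operatorname{Per}(F_s;O)+o(\varepsilon^2)$. Therefore (3.6) gives
$$\int_{\partial^*G^y\cap O}\big[\varepsilon^2(1-\rho^{p-1})+g(1-\nu\cdot N)\big]=\int_{\partial^*G^y\cap O}(1-g\,\nu\cdot N)\le\varepsilon^2\big(Cy^2+o(1)\big).$$
By (3.9) and (3.2), $U$ is bounded on $\partial^*G^y\cap O$, and so $\rho\le1+o(1)$ there. Hence
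$$\int_{\partial^*G^y\cap O}\big[(1-\rho^{p-1})_++(1-\nu\cdot N)\big]\le Cy^2+o(1).$$
Now $1-\nabla u\cdot N=(1-\rho)+\rho(1-\nu\cdot N)$, and $N\to e_n$ uniformly on the graph over $B'_1$. We conclude that, uniformly in $y\in[0,1]$,
$$\int_{B'_1}\big(1-u_n(x',h_s(x')+\varepsilon y)\big)\,dx'\le Cy^2+o(1).$$
Integrating over $y\in(0,\ell)$, where $\ell\le1$, yields
$$\big\langle U(x',h_s(x')+\varepsilon\ell)\big\rangle_{B'_1}\ge s+\ell-C_1\ell^3-o(1),\qquad C_1=C_1(n,p).$$

Suppose $\tau\le\tau_0(n,p)$ is small, and take $\ell=\tau+\tau^2$. Then $\ell-C_1\ell^3>\tau$. By (3.14) at level $t$, we must have $h_t<h_s+\varepsilon\ell$ at some point of $B'_1$.

The difference $h_t-h_s$ solves a linear uniformly elliptic equation in divergence form with no lower-order terms. By (3.16), the solution $(h_t-h_s)/\varepsilon-\tau$ becomes nonnegative after adding a constant $o(1)$. Harnack's inequality gives
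$$\limsup\ \sup_{B'_5}\Big|\frac{h_t-h_s}\varepsilon-\tau\Big|\le C(n)\,\tau^2.$$
For arbitrary good $s<t$, sum this estimate over a partition of $[s,t]$ by good levels. Letting the mesh tend to zero proves (3.15).

### Step 5. Straightening the layer

Fix a good level $s_0$ and put $h=h_{s_0}-\varepsilon s_0$. This function also solves the minimal surface equation. Define
$$w(x',y)=U(x',h(x')+\varepsilon y).$$
By (3.15), $(h_s-h)/\varepsilon\to s$ uniformly in $B'_5$ for each good $s$. Apply (3.14) to finite, increasingly dense sets of good levels. We obtain
$$w\to y\quad\text{uniformly in }B'_5\times(-5,5).$$
We also obtain that the set $\{|x|\le2,\ |U|\le2\}$ eventually lies in the region $\{|x'|\le2,\ |y|\le3\}$.

Let $X(x)=(x',(x_n-h)/\varepsilon)$ and $\mathbf n=(-\nabla h,1)$. Regarding $h$ as a function of $x$, we have
$$\nabla u=w_y\mathbf n+\varepsilon(\nabla'w,0),\qquad D^2u=\varepsilon\,DX^TD^2w\,DX-w_yD^2h.\tag{3.17}$$
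Where $|\nabla w-e_n|<1/2$, we have $u_n=w_y>0$. So $w$ is smooth there and satisfies
$$A_j:D^2w=\varepsilon^{-1}w_y\,b:D^2h,\qquad A_j=DX\,b\,DX^T.\tag{3.18}$$
Through (3.17), we regard $A_j$ and the right side of (3.18) as functions of $(x',\nabla w)$.

Since $\Pi\nabla u=0$, we have $\varepsilon^{-1}\Pi\mathbf n=-\Pi(\nabla'w,0)/w_y$. Thus
$$A_j\zeta\cdot\zeta=\Big|\Pi\Big(\zeta'-\zeta_n\frac{\nabla'w}{w_y},0\Big)\Big|^2+\frac{\lambda}{\varepsilon^2}\big(\varepsilon\nu'\cdot\zeta'+\zeta_n\,\nu\cdot\mathbf n\big)^2.$$
These coefficients converge in $C^\infty$ to those of the positive definite form
$$|\zeta'-\zeta_n\nabla'w/w_y|^2+(p-1)w_y^{p-1}\zeta_n^2.$$

Let $\Pi_0$ be the orthogonal projection onto $\mathbf n^\perp$. The minimal surface equation says that $\Pi_0:D^2h=0$. So the right side of (3.18) equals
$$w_y\Big(\frac{\Pi-\Pi_0}\varepsilon+\frac\lambda\varepsilon\,\nu\otimes\nu\Big):D^2h.$$
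The matrix in parentheses is bounded in every $C^k$, because $\nu$ is parallel to $\mathbf n+\varepsilon(\nabla'w,0)/w_y$. Since $D^2h\to0$ in $C^\infty$, the right side of (3.18) tends to zero in $C^\infty$.

Lemma 2.1 now bounds $w$ in $C^2$ near $\{|x'|\le2,\ |y|\le3\}$. By (3.17), $|D^2u|\le C/\varepsilon$ on $\{|x|\le2,\ |U|\le2\}$, with $C$ independent of $j$. This contradiction proves Proposition 3.1. ∎

## 4. Proof of Theorem 1

Take $\alpha$ from Proposition 3.1. The proposition remains true when $\alpha$ is decreased, so we may assume $\alpha(p-1)\le2$.

Fix $x_0\in B_1$. For $0<r\le1$ put
$$M_r=2Lr^\alpha,\qquad\varepsilon_r^2=\frac{M_r^{p-1}}{1+M_r^{p-1}},\qquad\ell_r=r\varepsilon_r,$$
$$D_r=\{x:\ |x-x_0|\le r,\ |u(x)-u(x_0)|\le M_r\ell_r\}.$$
All of these increase with $r$. Moreover $\ell_r\ge r^2/2$, so
$$M_r\le CL\,\ell_r^{\alpha/2}.\tag{4.1}$$

Let $r_*$ be the supremum of those $r$ for which $\max_{D_r}|\nabla u|\ge M_r$, with $r_*=0$ if there are none. Then $r_*\le2^{-1/\alpha}$. For positive $r\in[r_*,1]$ we have $|\nabla u|\le M_r$ on $D_r$. Following segments from $x_0$, we deduce that
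$$\overline B_{\ell_r}(x_0)\subset D_r\qquad(r\ge r_*).\tag{4.2}$$

Suppose $r_*>0$, and write $M,\varepsilon,\ell$ for the values at $r_*$. There is $x_1\in D_{r_*}$ with $|\nabla u(x_1)|=M$. The function
$$\tilde u(x)=\frac{u(x_1+r_*x)-u(x_1)}{r_*M}$$
is an $\varepsilon$-solution in $B_{1/\alpha}$, since $r_*(1+1/\alpha)\le1$.

We check (3.1). Let $T=1+|x|+|\tilde u(x)|/\varepsilon$.

* If $Tr_*\le1$, then $x_1+r_*x\in D_{Tr_*}$. So $|\nabla\tilde u(x)|\le M_{Tr_*}/M=T^\alpha$.
* If $Tr_*>1$, then $|\nabla\tilde u(x)|\le L/M\le r_*^{-\alpha}\le T^\alpha$.

The rescaled copy of $D_{r_*}$ lies in $\{|x|\le2,\ |\tilde u|\le2\varepsilon\}$. Proposition 3.1 and (4.2) therefore give
$$|D^2u|\le CM/\ell\quad\text{in }B_\ell(x_0).\tag{4.3}$$

Now let $0<|y-x_0|\le1/2$, and choose $r$ with $\ell_r=|y-x_0|$. If $r\ge r_*$, then (4.2) gives $|\nabla u(y)-\nabla u(x_0)|\le2M_r$. If $r<r_*$, then (4.3) bounds this difference by $CM\ell_r/\ell$. In both cases (4.1) yields
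$$|\nabla u(y)-\nabla u(x_0)|\le CL|y-x_0|^{\alpha/2}.$$
For $|y-x_0|>1/2$ this bound is trivial. Theorem 1 follows with $\alpha_0=\alpha/2$. ∎

## 5. Proof of Theorem 2

Parabolic scaling corresponds to the exponent $1/2$ in time. We show that time increments obey a strictly better exponent, which makes the equation approximately stationary at small scales. In this section, constants $C$ may depend on $L$.

**Lemma 5.1.** There are $\kappa>0$ and $N_0$, depending only on $n$ and $p$, with the following property. Let $u$ solve (1.1) in $Q_1$ with $|\nabla u|\le L$. Let $0<r<1/8$, and suppose $\|f\|_{L^1(Q_1)}\le r^{N_0}$. Then there is a solution $w=w(x)$ of $\Delta_1w+\Delta_pw=0$ in $B_r$ such that
$$\langle|\nabla w|^p\rangle_{B_r}\le C,\qquad\langle|\nabla u-\nabla w|\rangle_{Q_r}\le Cr^\kappa.$$

*Proof.* Put $q=\max(p,2)$, $\gamma=1/(2q)$, $m=4q^2(n+2)$ and $N_0=2m$.

*Time increments.* For $0<\tau\le r^2$, let $v(x,t)=u(x,t)-u(x,t-\tau)$ on $Q_{1/2}$. The equation gives
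$$v=\operatorname{div}S+f_\tau,\qquad S=\int_{t-\tau}^t\sigma,\qquad f_\tau=\int_{t-\tau}^tf.\tag{5.1}$$
Here $|S|\le C\tau$ and $\|f_\tau(\cdot,t)\|_{L^1}\le r^{N_0}$. Testing (5.1) with a fixed bump function and using $|\nabla v|\le2L$ shows that $|v|\le C$.

Since the gradients are bounded, monotonicity gives
$$\big(\sigma(x,t)-\sigma(x,t-\tau)\big)\cdot\nabla v\ge c|\nabla v|^q.$$
Let $0\le\zeta\le1$ be smooth and vanish near the parabolic boundary of $Q_{1/2}$. Test the equation for $v_t$ with $\zeta|v|^kv$, where $k\ge0$. This is justified by mollifying in $x$, since $v$ and $\nabla v$ are bounded. The term at the final time has a good sign, and we obtain
$$\iint\zeta|v|^k|\nabla v|^q\le C\iint\big(|\nabla\zeta||v|^{k+1}+|\zeta_t||v|^{k+2}\big)+Cr^{N_0}.\tag{5.2}$$

Next, testing (5.1) with $\zeta|v|^{m-2}v$ gives
$$\iint\zeta|v|^m\le C\tau\iint\big(\zeta|v|^{m-2}|\nabla v|+|\nabla\zeta||v|^{m-1}\big)+Cr^{N_0}.$$
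By Young's inequality, for any $\delta>0$,
$$\tau|v|^{m-2}|\nabla v|\le\delta|v|^m+C_\delta\tau^q|v|^{m-2q}|\nabla v|^q.$$
Take $\zeta=\chi^m$, where $\chi$ is a fixed cutoff equal to $1$ on $Q_{1/4}$. Using (5.2) with $k=m-2q$ and $|v|\le C$, we get
$$\iint|\chi v|^m\le C\tau^q\iint|\chi v|^{m-2q+1}+C\tau\iint|\chi v|^{m-1}+Cr^{N_0}.$$
A second use of Young's inequality gives
$$\|\chi v\|_{L^m}\le C\big(\tau^{q/(2q-1)}+r^2\big)\le Cr^{1+1/(2q-1)}.$$
By the choice of $m$, it follows that
$$\langle|v|^m\rangle_{Q_{2r}}^{1/m}\le Cr^{1+\gamma}.\tag{5.3}$$

Now use (5.2) with $k=0$ and a cutoff between $Q_r$ and $Q_{2r}$. This gives $\langle|\nabla v|^q\rangle_{Q_r}\le Cr^\gamma$. Let $\bar u(x)$ be the average of $u(x,\cdot)$ over $(-r^2,0)$. Averaging over $\tau\in(0,r^2)$, we find
$$\langle|\nabla u-\nabla\bar u|\rangle_{Q_r}\le Cr^{\gamma/q}.\tag{5.4}$$

*Stationary replacement.* Let $E(\xi)=|\xi|+|\xi|^p/p$. Let $w$ minimize $\int_{B_r}E(\nabla w)$ with boundary values $\bar u$. Then $w$ is a weak solution and $\langle|\nabla w|^p\rangle_{B_r}\le C$. By the maximum principle, $\varphi=w-\bar u$ satisfies $|\varphi|\le2Lr$.

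Take $\tau=r^2/2$ and put
$$\bar\sigma(x)=\tau^{-2}\int_{-\tau}^0S(x,t)\,dt=\int\sigma(x,t)\,\theta(t)\,dt.$$
Here $\theta$ is a probability density on $(-r^2,0)$ with $\theta\le2/r^2$. By (5.1) and (5.3), $\langle|\operatorname{div}\bar\sigma|\rangle_{B_r}\le Cr^{\gamma-1}$. Therefore
$$|\langle\bar\sigma\cdot\nabla\varphi\rangle_{B_r}|\le Cr^\gamma.$$
Since $\sigma\in\partial E(\nabla u)$, we have a.e.
$$E(\nabla w)\ge E(\nabla\bar u)+\sigma\cdot\nabla\varphi-C|\nabla u-\nabla\bar u|.$$
Integrate this against $\theta$, average over $B_r$, and use (5.4). Together with the minimality of $w$ and the uniform convexity of $|\xi|^p$, this yields
$$c\,\big\langle(|\nabla w|+|\nabla\bar u|)^{p-2}|\nabla\varphi|^2\big\rangle_{B_r}\le\big\langle E(\nabla\bar u)-E(\nabla w)\big\rangle_{B_r}\le Cr^{\gamma/q}.$$
Hölder's inequality gives $\langle|\nabla\varphi|\rangle_{B_r}\le Cr^{\gamma/q^2}$. With (5.4), this proves the lemma with $\kappa=\gamma/q^2$. ∎

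*Proof of Theorem 2.* Fix $(x_0,t_0)\in Q_{3/2}$ and a small $R>0$. The function
$$u_R(x,t)=R^{-1}u(x_0+Rx,t_0+R^2t)$$
solves (1.1) in $Q_1$ and has gradient bounded by $L$. By (1.2), its right side has $L^1$ norm at most $KR^\beta$.

Put $r=R^{\beta/(2N_0)}$ and $\vartheta=r^{\kappa/(n+3)}$. For $R$ small, Lemma 5.1 applies to $u_R$, and $\vartheta<1/4$. By (A) and the rescaled Theorem 1, the resulting function $w$ satisfies $|\nabla w-\nabla w(0)|\le C\vartheta^{\alpha_0}$ in $B_{\vartheta r}$. Hence
$$\langle|\nabla u-\nabla w(0)|\rangle_{Q_{\vartheta rR}(x_0,t_0)}\le C\vartheta^{\alpha_0}+C\vartheta^{-n-2}r^\kappa\le C\vartheta^{\alpha_0}.$$
Both $\vartheta$ and $\varrho=\vartheta rR$ are positive powers of $R$, with exponents depending only on $n,p,\beta$. So the mean oscillation of $\nabla u$ on $Q_\varrho(x_0,t_0)$ is at most $C\varrho^\alpha$ for all small $\varrho$, with $\alpha=\alpha(n,p,\beta)>0$. The parabolic Campanato criterion completes the proof. ∎

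## 6. Proof of Theorem 4

It suffices to take $n=2$, since dummy variables can be added. The example comes from the classical hodograph transformation, and we verify it directly. Its facet is the region bounded by an astroid,
$$\mathcal A=\{|x_1|^{2/3}+|x_2|^{2/3}\le1\}.$$

For $x\notin\mathcal A$ there are unique $\mu>0$ and $a,b\in\mathbb R$ such that
$$x_1=a^3+\mu a,\qquad x_2=b^3+\mu b,\qquad a^2+b^2=1.$$
Indeed, the first two equations determine $a$ and $b$ for each $\mu\ge0$. As $\mu$ increases, $a^2+b^2$ decreases strictly from $|x_1|^{2/3}+|x_2|^{2/3}$ to $0$. The functions $\mu,a,b$ are smooth outside $\mathcal A$. They extend continuously to $\partial\mathcal A$, where $\mu=0$.

Outside $\mathcal A$ define
$$u=\tfrac23\mu^2ab,\qquad\psi=\tfrac34\big(1+\tfrac23\mu\big)^2(a^2-b^2).$$
Using $a\,da+b\,db=0$ and $a^4-b^4=a^2-b^2$, we compute
$$b\,dx_1+a\,dx_2=\mu\,d(ab)+2ab\,d\mu,$$
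$$a\,dx_1-b\,dx_2=\tfrac34\big(1+\tfrac23\mu\big)\,d(a^2-b^2)+(a^2-b^2)\,d\mu.$$
It follows that
$$\nabla u=\tfrac23\mu\,(b,a),\qquad(-\partial_2\psi,\partial_1\psi)=\big(1+\tfrac23\mu\big)(b,a)=\frac{\nabla u}{|\nabla u|}+\nabla u.$$
Setting $u=0$ on $\mathcal A$ gives a function $u\in C^1(\mathbb R^2)$.

It remains to extend $\psi$ to $\mathcal A$ with $|\nabla\psi|\le1$. Let $\mathcal A_+$ be the part of $\mathcal A$ in the closed first quadrant. On its curved side, $\psi+\frac34=\frac32a^2$ is the arc length from $(0,1)$. This side is a shortest path in $\mathcal A_+$, as one sees by projecting onto the convex set
$$\{x_1,x_2\ge0,\ x_1^{2/3}+x_2^{2/3}\ge1\}.$$
So we may define $\psi+\frac34$ in $\mathcal A_+$ as the intrinsic distance from $(0,1)$, and extend it by even reflection in both axes.

The resulting $\psi$ is locally Lipschitz in $\mathbb R^2$, with $|\nabla\psi|\le1$ a.e. in $\mathcal A$. Hence $\sigma=(-\partial_2\psi,\partial_1\psi)$ is divergence free and has the required form $z+\nabla u$. Thus $u$ is a weak solution.

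Finally, approach the cusp $(0,1)$ along the line $x_2=1$. There $\mu=(1-b^3)/b\sim\frac32a^2$ and $x_1\sim\frac52a^3$. Therefore
$$|\nabla u(x_1,1)|\sim\big(\tfrac25|x_1|\big)^{2/3}\quad\text{as }x_1\to0,\qquad\nabla u(0,1)=0.$$
So $u\notin C^{1,\alpha}_{\rm loc}$ for any $\alpha>2/3$. ∎
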